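\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\def\R{\mathbf{R}}
\def\one{\mathbf{1}}
\def\LL{\mathcal{L}}
\def\HH{\mathcal{H}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{rem}[thm]{Remark}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1}}

\title{Hilbert transform along measurable vector fields constant on Lipschitz curves: the full range of exponents and an estimate near $L^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Hilbert transform along a measurable planar vector field that is constant on the leaves of a transversal bi-Lipschitz foliation is shown to be bounded on $L^p$ for every $1<p<\infty$. Guo had obtained the range $p>3/2$. The norm grows at most like a power of $1/(p-1)$ as $p\to1$, so the operator maps $L(\log L)^A$ locally into $L^1$.
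\end{abstract}

\section{Statement of the main result}

Guo \cite{G1,G2} studied the directional Hilbert transform
\[
H_vf(z)=\mathrm{p.v.}\int_\R f(z-\tau v(z))\,\frac{d\tau}{\tau}
\]
for fields that are constant on each curve of a Lipschitz family and change arbitrarily from one curve to the next. He obtained $L^p$ bounds for $p>3/2$. We remove this restriction and control the operator as $p$ approaches $1$.

\begin{thm}[Main Theorem]\label{main}
Let $\Lambda\ge1$, and let $h:\R^2\to\R$ be a Lipschitz function with
\begin{equation}\label{hyp}
\Lambda^{-1}\le \partial_1h+\theta\,\partial_2h\le\Lambda\quad\text{a.e., for all }|\theta|\le1 .
\end{equation}
Let $u:\R\to[-1,1]$ be measurable and put $v=(1,u(h))$. Then $H_v$ is bounded on $L^p(\R^2)$ for all $1<p<\infty$. Moreover, there is an absolute constant $A$ such that
\begin{equation}\label{growth}
\|H_vf\|_p\le C_\Lambda(p-1)^{-A}\|f\|_p,\qquad 1<p\le2 .
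\end{equation}
\end{thm}

Condition \eqref{hyp} contains the hypothesis $\|\nabla h-(1,0)\|_\infty\ll1$ of the main theorem of \cite{G2}. We shall prove \eqref{growth}. For $p>2$ we quote the earlier result.

\begin{thm}[{\cite[Theorem 1.1 and Corollary 1.3]{G2}}]
For $v$ as above, $H_v$ is bounded on $L^p$ for $3/2<p<\infty$.
\end{thm}

Yano's extrapolation theorem \cite{Y} turns \eqref{growth} into an estimate near $L^1$.

\begin{cor}\label{yano}
If $f$ is supported in a disc $D$, then
\[
\int_D|H_vf|\le C_\Lambda\Big(|D|+\int_D|f|\log^A(e+|f|)\Big).
\]
\end{cor}

\begin{rem}
Constant fields show that $A\ge1$, so polynomial growth is the correct type of behaviour. We do not determine the least $A$.
\end{rem}

The exponent $3/2$ goes back to Bateman and Thiele \cite{BT}, who treated the one-variable fields $h(x,y)=x$ and left its sharpness open. They built on the single annulus estimates of Lacey and Li \cite{LL1} and Bateman \cite{Ba}. To our knowledge, \eqref{growth} and Corollary \ref{yano} are new even for one-variable fields.

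For Lipschitz fields, Di Plinio, Guo, Thiele and Zorin-Kranich \cite{DGTZ} reduced $L^2$ bounds for the truncated transform to a single frequency band. Recent preprints prove the $L^2$ bound \cite{OA}, and the $L^p$ bounds for $p\ge2$ when the slope is Lipschitz in the vertical variable \cite{Lo}. The slope $u(h)$ need not be continuous on any line, so these results do not apply to it.

The new ingredient is a covering estimate for parallelograms of arbitrary lengths and widths, Proposition \ref{cover}. It holds in every $L^q$, $q\ge2$, and loses only a power of $q\log(1/\delta)$, where $\delta$ is the popularity of the parallelograms. To prove it we group the parallelograms into nearly parallel bundles, using partitions of the slopes that are changed only rarely. An entropy inequality controls the square function of each bundle. The final step, which bounds an $L^q$ norm by the square root of a lower norm, is in the spirit of Nagel, Stein and Wainger \cite{NSW}. Selection by a transversal maximal function comes from C\'ordoba and Fefferman \cite{CF} and Lacey and Li \cite{LL2}. The passage from localised $L^2$ bounds to vector-valued bounds is taken from \cite{BT}, and the use of beta numbers to add up frequency annuli from \cite{G1,G2}.

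\medskip
{\bf Organization of paper:} Section \ref{sym} normalises the field. Section \ref{strat} derives the Main Theorem from a vector-valued inequality and states the covering estimate. Section \ref{tf} recalls the time-frequency decomposition. The vector-valued inequality is proved in Section \ref{vv} and the covering estimate in Section \ref{cov}.

\section{Reduction by the symmetries}\label{sym}

Let $\epsilon=1/(4\Lambda^2)$, and cut $[-1,1]$ into intervals of length at most $\epsilon/2$. It suffices to estimate $H_vf$ where $u(h)$ lies in one of them, say with centre $\theta_0$. We may set $u=\theta_0$ elsewhere. The substitution $y=\theta_0x+\epsilon y'$ then reduces matters to
\begin{equation}\label{norm}
|u|\le\tfrac14,\qquad \Lambda^{-1}\le\partial_1h\le\Lambda,\qquad|\partial_2h|\le\tfrac14\partial_1h ,
\end{equation}
which we assume from now on. Implicit constants may depend on $\Lambda$, while exponents denoted by $C$ are absolute.

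Each \emph{leaf} $\Gamma_t=\{h=t\}$ is a graph $x=g_t(y)$ with $|g_t'|\le1/4$, and $(t,y)\mapsto(g_t(y),y)$ is bi-Lipschitz. We write $M$ for the Hardy--Littlewood maximal operator and $M_\Gamma$ for the one-dimensional maximal operator along the leaves.

\section{Strategy of the proof of the Main Theorem}\label{strat}

Take a smooth even multiplier $\mathcal C$, homogeneous of degree zero, equal to $1$ for $|\xi_1|\le|\xi_2|/2$ and supported in $|\xi_1|\le|\xi_2|$. Write $\mathcal C=\sum_kP_k$, where the $P_k$ are dilates of one smooth multiplier and live on $2^{-k-1}\le|\xi_2|\le2^{-k+1}$. Thus $2^k$ always denotes a spatial width.

\begin{prop}\label{vector}
For $1<p\le2$,
\[
\Big\|\Big(\sum_k|H_vP_kf_k|^2\Big)^{1/2}\Big\|_p\lesssim(p-1)^{-C}\Big\|\Big(\sum_k|f_k|^2\Big)^{1/2}\Big\|_p .
\]
\end{prop}

For a function $\phi$ on $\R$ with primitive $\Phi$, put
\[
\beta_k\phi(y)=2^{-k}\inf_{a\text{ affine}}\ \sup_{|y'-y|\le2^k}|\Phi(y')-a(y')| ,
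\]
and let $A_k\phi(y)$ be the mean of $|\phi|$ on $[y-2^k,y+2^k]$. The theorem of Dorronsoro and Jones \cite{D,J} states that $\sum_k\|\beta_k\phi\|_2^2\lesssim\|\phi\|_2^2$. By localisation, for every interval $J$,
\begin{equation}\label{carl}
\sum_{2^k\le|J|}\int_J(\beta_{k+j}g_t')^2\lesssim(1+j)|J|,\qquad j\ge0 .
\end{equation}

\pf{Finishing the proof of the Main Theorem:} let $f$ be a Schwartz function. By \eqref{norm}, $H_v(f-\mathcal Cf)=H_{(1,0)}(f-\mathcal Cf)$, which satisfies \eqref{growth}.

Choose a Schwartz function $\psi$ such that $\hat\psi=1$ on the support of the symbol of $P_0$, and $\hat\psi$ is supported in $\{|\xi_2|\sim1,\ |\xi_1|\le2|\xi_2|\}$. Put $\psi_k=4^{-k}\psi(2^{-k}\cdot)$ and $f_{k,r}=(\psi_k*f)(\cdot+(2^kr,0))$. On $\Gamma_t$ the operator $H_vP_k$ agrees with a convolution operator, which $\psi_k$ reproduces. Writing $g=g_t$, we get for test functions $\phi$
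\[
\int H_vP_kf(g(y),y)\,\phi(y)\,dy=\iint H_vP_kf_{k,r}(g(y),y)\,\Theta_{k,r}\phi(y)\,dy\,dr,
\]
where
\[
\Theta_{k,r}\phi(y)=2^{-k}\int\psi\Big(\frac{g(y')-g(y)}{2^k}-r,\frac{y'-y}{2^k}\Big)\phi(y')\,dy' .
\]
The kernels of $\Theta_{k,r}$ are Lipschitz bumps at scale $2^k$, with constants that decay rapidly in $r$. By the support of $\hat\psi$, the integral of $\psi$ over any line $x=ay+b$ with $|a|\le1/4$ vanishes. Comparing $g$ with an affine function therefore gives
\[
|\Theta_{k,r}1|\lesssim_N(1+|r|)^{-N}\sum_{j\ge0}2^{-j}\beta_{k+j}g' .
\]
By \eqref{carl}, the $T(1)$ theorem for square functions \cite{CJ} and Calder\'on--Zygmund theory, $(\sum_k|\Theta_{k,r}\phi|^2)^{1/2}$ has $L^{p'}$ norm $\lesssim_N p'(1+|r|)^{-N}\|\phi\|_{p'}$. Duality on each leaf and Minkowski's inequality yield
\[
\|H_v\mathcal Cf\|_p\lesssim_Np'\int(1+|r|)^{-N}\Big\|\Big(\sum_k|H_vP_kf_{k,r}|^2\Big)^{1/2}\Big\|_p\,dr .
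\]
Now apply Proposition \ref{vector} and the Littlewood--Paley inequality
\[
\Big\|\Big(\sum_k|f_{k,r}|^2\Big)^{1/2}\Big\|_p\lesssim p'(1+|r|)^C\|f\|_p.\qquad\Box
\]

Proposition \ref{vector} rests on a geometric estimate.

\begin{defi}
A parallelogram is a set $R=\{x\in I,\ |y-\theta x-b|\le w\}$ with $0<w\le|I|$. We put $E(R)=\{z\in R:|u(h(z))-\theta|\le w/|I|\}$.
\end{defi}

\begin{prop}[Covering estimate]\label{cover}
Let $0<\delta\le1/2$ and $2\le q<\infty$. Consider finitely many parallelograms $R$, repetitions allowed, and pairwise disjoint sets $E_R\subset E(R)$ with $|E_R|\ge\delta|R|$. Let $E=\bigcup E_R$. Then there is $E'\subset E$ with $|E'|\ge|E|/2$ and
\[
\Big\|\sum_R\frac{|E_R\cap E'|}{|R|}\one_R\Big\|_q\lesssim\big(q\log(1/\delta)\big)^C|E|^{1/q}.
\]
\end{prop}

\begin{cor}\label{exc}
Let $|F|<\infty$ and $0<\lambda\le1/2$. There is a set $\Omega$ with $|\Omega|\lesssim\lambda^{-1}\log^C(1/\lambda)|F|$ such that every $G\subset\R^2\setminus\Omega$ satisfies
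\begin{equation}\label{good}
|G\cap E(R)|\ge\lambda^4|R|\ \Longrightarrow\ |F\cap R|\le\lambda|R|\qquad\text{for all parallelograms }R.
\end{equation}
\end{cor}

\pf{Proof of Corollary \ref{exc}:} let $\Omega$ be the union of a maximal disjoint family of sets $E_R\subset E(R)$ with $|E_R|\ge\lambda^4|R|$ and $|F\cap R|>\lambda|R|$. The family is countable, and maximality gives \eqref{good}. For a finite subfamily with union $E$, integrate the function in Proposition \ref{cover} over $F$. This gives
\[
\lambda|E|\lesssim(q\log(1/\lambda))^C|E|^{1/q}|F|^{1/q'}.
\]
Take $q=2+\log(1/\lambda)$. $\Box$

\section{Time-frequency decomposition}\label{tf}

We recall the discretisation of Lacey and Li \cite{LL1} in the form used by Bateman \cite{Ba}; see also \cite[Section 5]{G2}. Everything in this section holds for an arbitrary bounded measurable slope. By dilation we describe only width one.

Let $\omega\subset[-2,2]$ be a dyadic interval of length $2^{-l}\le1$. Tile the plane by translates $s$ of a parallelogram with vertical sides of length one and slope the centre of $\omega$, lying over dyadic intervals $I_s$ of length $2^l$. Put $\omega_s=\omega$, with halves $\omega_{s,1},\omega_{s,2}$. Each tile carries an $L^2$ normalised Schwartz wave packet $\varphi_s$ adapted to $s$, with Fourier support in $\{|\xi_2|\sim1,\ -\xi_1/\xi_2\in\omega_{s,1}\}$. Applying the piece of length $2^l$ of the directional operator to $\varphi_s$ gives a function $\phi_s$, which vanishes unless $u(h)\in\omega_{s,2}$. A \emph{model operator} is a finite sum
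\[
\HH f=\sum_s\langle f,\varphi_s\rangle\phi_s .
\]
Up to an error $O(Mf)$, the function $H_vP_kf$ is a limit of bounded multiples of averages of $\HH P_kf$. Here $\HH$ runs over model operators of width $2^k$ on translated grids.

Write $s\le s'$ if $\omega_{s'}\subset\omega_s$ and $s\subset10s'$. This holds whenever $\omega_{s'}\subset\omega_s$ and the tiles meet. A \emph{tree} with top tile $R$ is a set of tiles $s\le R$. It is a \emph{$1$-tree} if $\omega_R\cap\omega_{s,1}=\emptyset$ for all its tiles. Let $\chi_s$ be the function $(1+|z|)^{-100}$, transported affinely from the unit square to $s$. For sets $F,G$ of finite measure and a finite collection $\mathbf S$, define
\begin{gather*}
\operatorname{dense}(s)=\sup_{s'\ge s}\frac1{|s'|}\int_{G\cap E(s')}\chi_{s'},\qquad
\Sigma(\mathbf S)=\sum_{s\in\mathbf S}|\langle\one_F,\varphi_s\rangle\langle\phi_s,\one_G\rangle|,\\
\operatorname{size}(\mathbf S)=\sup\Big(\frac1{|R|}\sum_{s\in\mathbf T}|\langle\one_F,\varphi_s\rangle|^2\Big)^{1/2}.
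\end{gather*}
The last supremum is over $1$-trees $\mathbf T\subset\mathbf S$ with top $R$. We quote two lemmas.

\begin{lem}[Tree lemma, \cite{LL1,Ba}]\label{tree}
If $\mathbf T$ is a tree with top $R$ whose tiles have density at most $\delta$, then $\Sigma(\mathbf T)\lesssim\delta\operatorname{size}(\mathbf T)|R|$.
\end{lem}

\begin{lem}[Size lemma, \cite{LL1,Ba}]\label{size}
If $\operatorname{size}(\mathbf S)\le\sigma$, one can remove from $\mathbf S$ trees whose tops have total area $\lesssim\sigma^{-2}|F|$ so that the rest has size at most $\sigma/2$.
\end{lem}

\section{The vector-valued inequality: proof of Proposition \ref{vector}}\label{vv}

\begin{lem}\label{restr}
Let $\HH$ be a model operator, $|f|\le\one_F$ and $|g|\le\one_G$. Then
\begin{equation}\label{r1}
|\langle\HH f,g\rangle|\lesssim\min\big(|F|^{1/2}|G|^{1/2},\ |F|^{1/4}|G|^{3/4}\big).
\end{equation}
If $\lambda$ is small and \eqref{good} holds, then
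\begin{equation}\label{r2}
|\langle\HH f,g\rangle|\lesssim\lambda\log^3(1/\lambda)|G|+(\lambda|F||G|)^{1/2}.
\end{equation}
\end{lem}

\pf{Finishing the proof of Proposition \ref{vector}:} by the Fefferman--Stein inequality it suffices to treat a sequence of model operators $\HH_k$. Suppose that $\kappa=|F|/|G|$ is small. Take $\lambda$ to be a large multiple of $\kappa\log^C(1/\kappa)$, so that Corollary \ref{exc} gives $|\Omega|\le|G|/2$. Use \eqref{r2} on $G\setminus\Omega$ and repeat with $G\cap\Omega$. After $O(\log(1/\kappa))$ steps the remaining set has measure $O(|F|)$ and we use \eqref{r1}. Hence, for all $F$ and $G$,
\begin{equation}\label{r3}
|\langle\HH f,g\rangle|\lesssim|F|\log^C(2+|G|/|F|).
\end{equation}

Keep $F,G,\lambda,\Omega$. Let $f,g$ be bounded by $1$ and supported on subsets of $F$ and $G\setminus\Omega$ of measures at most $2^i$ and $2^j$. With $a=2^{i-j}$, the estimates \eqref{r3}, \eqref{r2} and \eqref{r1} give
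\[
2^{-(i+j)/2}|\langle\HH f,g\rangle|\lesssim
\begin{cases}
a^{1/2}\log^C(1/a),&a\le\lambda,\\
\lambda^{1/2}\log^3(1/\lambda),&\lambda<a\le\lambda^{-2},\\
a^{-1/4},&a>\lambda^{-2}.
\end{cases}
\]
Decompose two $L^2$ functions into pieces of dyadic measure according to their decreasing rearrangements, and sum over $i-j$. We obtain
\begin{equation}\label{loc}
\|\one_{G\setminus\Omega}\HH\one_F\|_{2\to2}\lesssim\kappa^{1/2}\log^C(1/\kappa).
\end{equation}
The same summation with only \eqref{r1} and \eqref{r3} gives $\|\HH\|_{2\to2}\lesssim1$.

The set $\Omega$ does not depend on the width. Suppose that $\sum_k|f_k|^2\le\one_F$, and let $G$ have finite measure and lie in $\{\sum_k|\HH_kf_k|^2>\alpha^2\}$. By Cauchy--Schwarz and \eqref{loc},
\[
\alpha|G|\lesssim|F|\log^C(1/\kappa)\lesssim(p-1)^{-C}|F|^{1/p}|G|^{1/p'} .
\]
If $\kappa$ is not small, the $L^2$ bound gives the same final estimate. We have proved restricted weak type $(p,p)$ with constant $O((p-1)^{-C})$. Marcinkiewicz interpolation between $(1+p)/2$ and $2$ gives the proposition for $p\le7/4$. Interpolation with $L^2$ gives the rest. $\Box$

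\subsection{Proof of Lemma \ref{restr}}

By averaging over subsets we may take $f=\one_F$ and $g=\one_G$. We first show that
\begin{equation}\label{sz}
\operatorname{size}(\mathbf S)\lesssim a\log(2+1/a),\qquad\text{where } a=\max_{s\in\mathbf S}a_s,\quad a_s=\frac1{|s|}\int_F\chi_s .
\end{equation}
Shear and translate a $1$-tree so that its top lies along the $x$-axis. There are $O(1)$ tiles over each interval. Each $\varphi_s(\cdot,y)$ is a bump of mean zero adapted to $I_s$, with rapid decay in $y$. By the John--Nirenberg inequality it suffices to bound, for $s_0$ in the tree, the normalised $L^r(I_{s_0})$ norm of
\[
\Big(\sum_{I_s\subset I_{s_0}}|\langle\one_F,\varphi_s\rangle|^2\one_{I_s}/|I_s|\Big)^{1/2}
\]
for one $r\in(1,2]$. For the part of $F$ over $3I_{s_0}$, Minkowski's inequality in $y$ and the one-dimensional square function estimate give $O(a^{1/r}/(r-1))$. The rest contributes $O(a)$ by decay. Choosing $r-1\sim1/\log(2+1/a)$ proves \eqref{sz}. In particular all sizes are $O(1)$.

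Let $\mathbf S_\delta$ consist of the tiles with density in $(\delta,2\delta]$, where $\delta\lesssim1$ is dyadic. Each of them lies under a tile $s'$ for which
\begin{equation}\label{pop}
|G\cap E(2^is')|\gtrsim\delta\,2^{20i}|s'|
\end{equation}
for some $i\ge0$. For each $i$, select among these $s'$, longest first, a maximal family $\mathcal R_i$ with the sets $2^is'\times\omega_{s'}$ disjoint. Then
\begin{equation}\label{count}
\sum_{R\in\mathcal R_i}|R|\lesssim2^{-20i}|G|/\delta .
\end{equation}
Every $s\in\mathbf S_\delta$ satisfies $s\subset C2^iR$ and $\omega_s\supset\omega_R$ for some $i$ and $R\in\mathcal R_i$. The tiles attached to $R$ in this way form $O(4^i)$ trees, whose tops $R'$ are translates of $R$ inside $C2^iR$.

These tops have total area $\lesssim|G|/\delta$. By Lemma \ref{tree}, a subcollection of size $\sigma$ therefore contributes $O(\sigma|G|)$. Use Lemmas \ref{size} and \ref{tree} to reduce the size to $(\delta|F|/|G|)^{1/2}$. This gives
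\[
\Sigma(\mathbf S_\delta)\lesssim\min\big((\delta|F||G|)^{1/2},|G|\big).
\]
Summing in $\delta$ proves \eqref{r1}. It also accounts for all $\delta\le\lambda$ in \eqref{r2}.

Now let $\delta>\lambda$. By \eqref{pop}, the dilates $C2^{i+j}R$ with $1\le 2^j\le1/\lambda$ satisfy the premise of \eqref{good}. Estimating larger dilates trivially, we get
\[
\int_F\chi_{R'}^{1/2}\lesssim4^i\lambda|R| .
\]
Put $\tilde f(x)=\int\one_F\chi_{R'}^{1/2}\,dy$. For $s\le R'$ we have $a_s\lesssim\inf_{I_s}M\tilde f$. By the weak $(1,1)$ inequality, the tiles $s\le R'$ with $a_s\sim2^{-j}>\lambda$ form trees whose tops have total area $\lesssim2^j4^i\lambda|R|$. Apply \eqref{sz} and Lemma \ref{tree} to these trees and to the tree of remaining tiles. The tiles under $R'$ contribute $\lesssim\delta4^i\lambda\log^2(1/\lambda)|R|$. Summing over $R'$, then over $R$ and $i$ by \eqref{count}, and then over $\delta$, proves \eqref{r2}. $\Box$

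\section{The covering estimate: proof of Proposition \ref{cover}}\label{cov}

In this section $\LL$ stands for any quantity $\lesssim(q\log(1/\delta))^C$. Let $\gamma$ be a power of two comparable to $c/(q\log(1/\delta))$. The small constant $c$ will be fixed after \eqref{pair}.

\subsection{Reduction to dyadic boxes}

A parallelogram with $w>\gamma|I|/100$ lies in a disc of area $\lesssim|R|/\gamma$. Tested against a function $\phi$, all such parallelograms contribute $\lesssim\gamma^{-1}\int_EM\phi\le\LL|E|^{1/q}\|\phi\|_{q'}$.

For every other $R$ choose intervals $\omega\supset[\theta-w/|I|,\theta+w/|I|]$ and $I^*\supset h(R)$, each from one of three shifted dyadic grids, with $|\omega|\le16w/|I|$ and $|I|\le|I^*|\lesssim|I|$. Sort by the grids and by the ancestor of $\omega$ of length $\gamma$. There are $O(1/\gamma)$ families, so it suffices to treat one. After a shear the ancestor is $[0,\gamma)$ and $|g_t'|\le1/2$. Enlarge $R$ to the box
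\[
\{h\in I^*,\ |y-\theta x-b|\le|I^*||\omega|\},
\]
which has comparable area. Boxes under different maximal $I^*$ are disjoint, so we assume that all $I^*$ lie in one root interval.

From now on areas and norms refer to the comparable measure $dt\,dy$. For $z\in E_R$ put $I_z=I^*$, $\omega_z=\omega$, $2^{k_z}=|I_z||\omega_z|$ and $u_z=u(h(z))\in\omega_z$. Let $\ell_z$ be the axis of the box and $\theta_z$ its slope. For an interval $J$ define the \emph{profile}
\[
\mathsf s_{\theta,J}(x,y)=|J|^{-1}\one_J(y-\theta x).
\]
Let $\mathsf s_z$ be the profile with $\theta=\theta_z$ and $J=[b-2^{k_z},b+2^{k_z}]$, and let $a_z=|I_z|^{-1}\one_{I_z}(t)\,\mathsf s_z$. We shall discard an arbitrarily small fixed proportion of $E$, call the rest $E'$, and prove that
\begin{equation}\label{goal}
N=\int_{E'}a_z\,dz\qquad\text{satisfies}\qquad\|N\|_q\le\LL|E|^{1/q}.
\end{equation}

For dyadic $I$ and $S\subset[0,\gamma)$, the \emph{mass} of $S$ at $I$ is
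\[
\mu_I(S)=|\{t\in I:u(t)\in S\}|/|I| .
\]
After decreasing $\delta$ by a constant factor, $\mu_{I_z}(\omega_z)\ge\delta$. We may assume that no $\mu_I$ has atoms, by moving the values of $u$ inside dyadic intervals of the least length $|\omega_z|$.

We regard the decreasing dyadic intervals $I$ containing a random $t$ as time, and write $\hat I$ for the parent of $I$. For fixed $S$, $\mu_I(S)$ is a martingale. All constructions start at the root and are terminated one generation below the shortest $I_z$. We use the John--Nirenberg inequality in the following form. If $\alpha_I\ge0$ and $\sum_{I\subset I_0}\alpha_I|I|\le K|I_0|$ for all $I_0$, then for $s\ge1$
\begin{equation}\label{JN}
\frac1{|I_0|}\int_{I_0}\Big(\sum_{I\subset I_0}\alpha_I\one_I\Big)^s\le(CsK)^s .
\end{equation}
We call $K$ a Carleson constant of $(\alpha_I)$. We also use this elementary fact:
\begin{itemize}
\item[(P)] Suppose two lines have slopes in $[0,\gamma)$ that differ by $O(2^k/|I|)$. If they are $O(2^k)$ apart on one leaf $\Gamma_t$ with $t\in I$, then they are $O(2^k)$ apart on all such leaves.
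\end{itemize}

\subsection{Cells, tracks and bundles}

For $2^{k_z}\le2^k\le\gamma|I_z|$, let $\omega_{z,k}$ be the ancestor of $\omega_z$ of length $2^k/|I_z|$. The \emph{levels} are the numbers $d=(5/4)^n\delta\le1$ with $n\ge0$; there are $O(\log(1/\delta))$ of them. The pair $(z,k)$ has level $d$ if
\[
d\le\mu_{I_z}(\omega_{z,k})<\tfrac54d .
\]
Let $\omega_z^d$ be the smallest such $\omega_{z,k}$, if there is one. The constructions below are carried out separately for each level. Put $\eta=c_1\delta^2$ with $c_1$ small, and $\varepsilon=\eta^6$.

\pf{Cells.} For each $I$ we partition $[0,\gamma)$ into half-open intervals, called cells. Begin with the partition at $\hat I$, or with the trivial partition at the root. Split each cell of mass greater than $\frac32d$ into pieces of mass in $[2\eta,4\eta]$. Then, as long as two adjacent cells both have mass at most $\eta$, merge them.

Thus all cells have mass at most $\frac32d$. A cell created below the root has mass at most $4\eta$ at its creation. Of two adjacent cells, at least one has mass greater than $\eta$, so there are $O(1/\eta)$ cells at each time.

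We divide the life of a cell $S$ into \emph{epochs}. A new epoch begins when $\mu_I(S)$ differs by more than $\eta$ from its value at the start of the current one. The \emph{weight} $m$ of an epoch is that starting value plus $\eta$. Throughout the epoch, $\mu_I(S)\le m\le\mu_I(S)+2\eta$.

\pf{Tracks.} Each epoch carries three tracks, which are slopes $\theta(I)$ indexed by its intervals $I$. They inherit its weight. The first two are constant and equal to the endpoints of $S$.

For the third, note that the dyadic intervals inside $S$ of mass at least $d$ form a finite chain, because $\mu_I(S)<2d$. Let $\varpi(I)$ be the smallest of them, if any. Keep the previous value of $\theta$, initially the left endpoint of $S$, unless $\varpi(I)$ exists and does not contain that value. In that case let $\theta(I)$ be the left endpoint of $\varpi(I)$.

At any time $I$, the properties of the cells give
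\begin{equation}\label{wts}
\sum_{\text{tracks}}m\lesssim1,\qquad
\sum_{\text{tracks with }\theta(I)\in\omega}m\lesssim d\quad\text{for intervals $\omega$ with }\mu_I(\omega)\le\tfrac32d .
\end{equation}

Attach $z$ to the epoch, at time $I_z$, of the cell $S$ containing $u_z$. Within this epoch attach it to the third track if $\omega_z^d\subset S$. Otherwise $\omega_z^d$ contains an endpoint of $S$, and we use the track of that endpoint. In both cases $\theta(I_z)\in\omega_z^d$.

\pf{The set $E'$.} First discard $z$ if, for some level, the part of $\omega_z^d$ on one side of $u_z$ has mass less than $20\eta$ at $I_z$. This removes a proportion $O(\eta\delta^{-1}\log(1/\delta))=O(c_1)$ of each $E_R$.

Next, for an epoch $\mathcal E$ with cell $S$ and weight $m$, let $E_{\mathcal E}$ be the set of attached points and $N_{\mathcal E}=\int_{E_{\mathcal E}}a_z\,dz$. Discard $z\in E_{\mathcal E}$ if $M_\Gamma N_{\mathcal E}(z)>Km$. The weak $(1,1)$ inequality on the leaves with $u(t)\in S$ bounds the measure of these points by
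\[
\frac C{Km}\int_{E_{\mathcal E}}\mu_{I_z}(S)\,dz\le\frac CK|E_{\mathcal E}| .
\]
For each level the sets $E_{\mathcal E}$ are disjoint, so we take $K$ to be a large multiple of $\log(1/\delta)$. From now on $z$ ranges over the remaining set $E'$.

\begin{defi}
A $k$-stop of a track is an interval $I$ whose parent belongs to the epoch, and such that either $I$ does not belong to the epoch, or $\theta(I)$ and $\theta(\hat I)$ lie in different dyadic intervals of length $2^k/|I|$.

A bundle $B$ is a track together with an interval $I_B$ whose parent belongs to the epoch. Its slope is $\theta_B=\theta(\hat I_B)$, and its weight $m_B$ is that of the track.

A point $z$ belongs to $B$ at width $k$ if $(z,k)$ has the level of $B$, the point $z$ is attached to the track of $B$, and $I_B$ is a maximal $k$-stop strictly inside $I_z$. If there is such a point, $B$ is active at width $k$.
\end{defi}

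For each admissible pair $(z,k)$ the intervals $I_B$ partition $I_z$. For fixed $z$ and $B$, the widths at which $z$ belongs to $B$ form an interval of integers. If $z$ belongs to $B$ at width $k$, induction on $I$ shows that
\begin{equation}\label{star}
\theta(I)\text{ lies in the ancestor of }\omega_z\text{ of length }2^k/|I|,\qquad\hat I_B\subset I\subset I_z .
\end{equation}

Let $b_{z,B}$ be the value of $y-\theta_Bx$ where $\ell_z$ meets the leaf of the left endpoint of $I_B$. Let $J$ be a dyadic interval of length $2^k$. Define $\pi_B(J)$ as $|J|^{-1}$ times the $dz/|I_z|$ measure of the points that belong to $B$ at width $k$ and have $b_{z,B}\in J$. Write
\[
\pi_B=\pi_B^0+\pi_B^-+\pi_B^+ .
\]
Here $\pi_B^0$ comes from the points for which $k$ is their least width in $B$. The other points are sorted by the half of $J$ that contains $b_{z,B}$. Put
\[
f_B=\pi_B^0+|\pi_B^--\pi_B^+|,\qquad e_B=\frac{f_B^2}{\pi_B+\varepsilon}.
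\]
On the plane, let $\pi_{B,k}=\one_{I_B}(t)\,\pi_B(J)$, where $J$ has length $2^k$ and contains $y-\theta_Bx$. Define $f_{B,k}$ and $e_{B,k}$ likewise. Finally, let $\nu(z,t)$ be the number of bundles with $t\in I_B$ to which $z$ belongs at some width, and set
\[
\tilde N=\int_{E'}\nu(z,t)\,a_z\,dz,\qquad e=\sum_{B,k}e_{B,k}.
\]
Sums over bundles include all levels. We need three lemmas.

\begin{lem}\label{basic}
\begin{itemize}
\item[(i)] $\pi_B(J)\lesssim Km_B$.
\item[(ii)] For $1\le s\le2q$, the mean of $\nu(z,\cdot)^s$ over $I_z$ is at most $\LL^s$.
\item[(iii)] For fixed $z$ and $t$, the slope of the bundle has total variation $\lesssim\gamma\log(1/\delta)$ as a function of $k$.
\item[(iv)] On one track, from any time on, the expected number of bundles with $t\in I_B$ that are active at width $k$ is $O(1)$.
\end{itemize}
\end{lem}

\begin{lem}\label{entropy}
For $1\le r\le q$ we have $\|e\|_r\le\LL\|\tilde N\|_r$.
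\end{lem}

\begin{lem}\label{rank}
For the bundles active at width $k$ there are functions $\varrho_{B,k}\ge1$ on $\{t\in I_B\}$ with the following properties.
\begin{itemize}
\item[(a)] At every point, $\sum_{B:\,t\in I_B}(\pi_{B,k}+\varepsilon)/\varrho_{B,k}\le\LL$.
\item[(b)] On every line of slope $\theta_B$, the mean of $\varrho_{B,k}^{2q}$ over $t\in I_B$ is at most $\LL^{2q}$.
\end{itemize}
\end{lem}

\subsection{Finishing the proof of Proposition \ref{cover}}

For a function $\phi$ define, leaf by leaf,
\[
\tau_k\phi=\beta_{k+k_0}\phi+(\beta_{k+k_0}g_t')\,A_{k+k_0}\phi,
\]
where $k_0$ is a large constant.

\begin{claim}\label{beta}
For $1<p\le2$ we have $\|(\sum_k(\tau_k\phi)^2)^{1/2}\|_p\lesssim(p-1)^{-1}\|\phi\|_p$.
\end{claim}

We prove the claim at the end of this subsection. If a profile has support $\mathcal J$ on $\Gamma_t$, then
\[
\int\mathsf s_{\theta,J}\,\phi\,dy=\frac{[\phi]_{\mathcal J}}{1-\theta[g_t']_{\mathcal J}},
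\]
where brackets denote means. Let $\mathsf s,\mathsf s'$ be profiles with slopes $\theta,\theta'$, whose supports on $\Gamma_t$ have length $\sim2^k$ and lie within $O(2^k)$ of $y$. Then
\begin{equation}\label{diff}
\Big|\int_{\Gamma_t}(\mathsf s-\mathsf s')\phi\Big|\lesssim\tau_k\phi(t,y)+|\theta-\theta'|A_{k+k_0}\phi(t,y),
\end{equation}
the integral being taken with respect to height.

Fix $z$ and $t\in I_z$. For each admissible $k$ let $B$ be the corresponding bundle. Let $\mathsf s_{z,k}=\mathsf s_{\theta_B,J}$, where $J$ is dyadic of length $2^k$ and contains $b_{z,B}$. By \eqref{star} and (P), its support on $\Gamma_t$ is within $O(2^k)$ of $\ell_z$. With $2^{k^*}=\gamma|I_z|$, we have
\[
\mathsf s_z=(\mathsf s_z-\mathsf s_{z,k_z})+\sum_{k_z<k\le k^*}(\mathsf s_{z,k-1}-\mathsf s_{z,k})+\mathsf s_{z,k^*}.
\]
Pair this with $\phi$ and integrate against $dt\,dz/|I_z|$. There are three kinds of terms.

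The last term contributes $\lesssim\gamma^{-1}\int_EM\phi$.

The differences in which both profiles come from the same bundle $B$ add up, for each $J$, to
\[
(\pi_B^-(J)-\pi_B^+(J))\,(\one_{J^-}-\one_{J^+})(y-\theta_Bx).
\]
Here we apply \eqref{diff} with equal slopes.

Every other difference occurs at the least width of $z$ in some bundle, and we apply \eqref{diff} to it directly. The first term of \eqref{diff} is accounted for by $\pi_B^0$. In the second term, $A_{k+k_0}\phi$ is bounded by a multiple of the infimum of $M_\Gamma\phi$ on the support of $\mathsf s_z$ in $\Gamma_t$. The differences of slopes are summed by Lemma \ref{basic}(iii).

With $F_k=\sum_Bf_{B,k}$, we have shown that
\begin{equation}\label{pair}
\Big|\int N\phi\Big|\lesssim\sum_k\int F_k\,\tau_k\phi+\gamma\log(1/\delta)\int N\,M_\Gamma\phi+\gamma^{-1}\int_EM\phi .
\end{equation}
In the rest of this argument we divide the measure by $|E|$ when taking norms. The function $N$ is bounded with compact support, and $M_\Gamma$ has norm $O(q)$ on $L^{q'}$. Hence the middle term is absorbed if $c$ is small. Claim \ref{beta} gives
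\begin{equation}\label{NS}
\|N\|_q\le\LL\,(1+\|\mathcal S\|_q),\qquad\mathcal S^2=\sum_kF_k^2 .
\end{equation}

By Cauchy--Schwarz, Lemma \ref{rank}(a) and H\"older's inequality,
\[
\mathcal S^2\le\LL\sum_{B,k}\varrho_{B,k}e_{B,k}\le\LL\,e^{1-\frac1{2q}}\Big(\sum_{B,k}\varrho_{B,k}^{2q}e_{B,k}\Big)^{\frac1{2q}} .
\]
On $\{t\in I_B\}$ the function $e_{B,k}$ is constant along lines of slope $\theta_B$. By Lemma \ref{rank}(b), the last sum therefore has integral at most $\LL^{2q}\|e\|_1$. Also $\|e\|_1\le\LL$, by Lemmas \ref{entropy} and \ref{basic}(ii). With $r=(2q-1)/3$ we obtain
\[
\|\mathcal S\|_q^2\le\LL(1+\|e\|_r)\le\LL(1+\|\tilde N\|_r).
\]
Define $s$ by $1/r=(1-1/s)/q+1/s$, so that $1\le s\le2q$. Since
\[
\tilde N\le N^{1-1/s}\Big(\int\nu^sa_z\,dz\Big)^{1/s},
\]
Lemma \ref{basic}(ii) gives $\|\tilde N\|_r\le\LL(1+\|N\|_q)$. Now \eqref{NS} reads $\|N\|_q\le\LL(1+\|N\|_q)^{1/2}$, which proves \eqref{goal}. $\Box$

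\pf{Proof of Claim \ref{beta}:} we work on one leaf. The square function of $\beta_k\phi$ is bounded on $L^2$, so for this part it suffices to prove weak type $(1,1)$. Let $b$ be the bad part of a Calder\'on--Zygmund decomposition at height $\alpha$, with intervals $J$. Its primitive is $O(\alpha|J|)$ on each $J$ and vanishes elsewhere. For $y\notin\bigcup3J$,
\[
\beta_kb(y)^2\lesssim\alpha^24^{-k}\sum_{J:\ |J|\le2^k,\ \operatorname{dist}(y,J)\le2^k}|J|^2 .
\]
Summing in $k$ and integrating gives $O(\alpha^2\sum|J|)$, as required.

For the second part use $(A_k\phi)^2\le(M\phi)^{2-p}(A_k\phi)^p$ and H\"older's inequality. The Carleson embedding $\int\sum_k(\beta_kg_t')^2(A_k\phi)^p\lesssim\|M\phi\|_p^p$ follows from \eqref{carl}. Together they bound the norm by $C\|M\phi\|_p$. $\Box$

\subsection{Proof of Lemma \ref{basic}}

(i) Among the points counted in $\pi_B(J)$, where $|J|=2^k$, choose $z$ with $I_z$ minimal. Any other such point $z'$ has $I_{z'}\supset I_z$ and $k_{z'}\le k$. By \eqref{star}, $|\theta_{z'}-\theta_z|\le2^k/|I_z|$. By (P), the box of $z'$ meets the leaf of $z$ within $O(2^k)$ of $z$. Hence $\pi_B(J)\lesssim M_\Gamma N_{\mathcal E}(z)\le Km_B$.

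For the other parts only the third track needs an argument, since the first two stop only at the end of the epoch. For $z$ attached to the third track, let $\omega_z(I)$ be the smallest dyadic interval containing $\omega_z^d$ and all $\theta(I')$ with $I\subset I'\subset I_z$. Call $I$ a \emph{failure} if $\omega_z(I)\ne\omega_z(\hat I)$.

At a failure we have $\theta(I)\in\varpi(I)\setminus\omega_z(\hat I)$ and $\theta(\hat I)\in\omega_z(\hat I)\setminus\varpi(I)$. So these two dyadic intervals are disjoint, and $\omega_z(I)$ contains both. It follows that
\[
\mu_I(S\setminus\omega_z(\hat I))\ge d,\qquad\mu_I(S\setminus\omega_z(I))\le d/2 .
\]
The second inequality also holds at $I=I_z$. By the martingale maximal inequality, each further failure has conditional probability at most $1/2$.

By \eqref{star}, a first $k$-stop below $I_z$ that lies inside the epoch is a failure. Hence the number of bundles at one level is at most one plus the number of failures. This gives (ii).

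If $B'$ follows $B$ at the same level as $k$ increases, both slopes lie in $\omega_z(\hat I_{B'})$. These dyadic intervals increase strictly, so their lengths add up to at most $2\gamma$. A change of level costs at most $\gamma$. This gives (iii).

For (iv), observe that after a $k$-stop, a further active bundle requires a point $z$ of the track with $I_z$ inside that stop and $(z,k)$ of level $d$. From the first such $I_z$ on, another $k$-stop inside the epoch has probability at most $1/2$. $\Box$

\subsection{Proof of Lemma \ref{entropy}}

Fix $B$ and omit it from the notation. Let $\Phi(x)=(x+\varepsilon)\log(1+x/\varepsilon)$. Then $\Phi''(x)=1/(x+\varepsilon)$. By Lemma \ref{basic}(i), $1\le\Phi'\le\LL$ on $[0,\max\pi]$. The halves of $J$ satisfy $\pi(J^\pm)\ge2\pi^\pm(J)$. By Taylor's formula,
\[
\frac{\Phi(\pi(J^-))+\Phi(\pi(J^+))}2\ge\Phi(\pi(J))-\LL\pi^0(J)+\frac{(\pi^-(J)-\pi^+(J))^2}{4(\pi(J)+\varepsilon)} .
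\]
Multiply by $|J|$ and sum over $J\subset J_0$. The terms with $\Phi$ telescope, and $\pi$ vanishes on short intervals. Since $(\pi^0)^2\le\pi^0\pi$, we get
\begin{equation}\label{tele}
\sum_{J\subset J_0}e_B(J)|J|\le\LL\sum_{J\subset J_0}\pi^0(J)|J| .
\end{equation}
The sum on the right is the $dz/|I_z|$ measure of the points of $B$ with $b_{z,B}\in J_0$ whose least width in $B$ is at most $\log_2|J_0|$.

Fix $t\in I_B$, a function $\psi\ge0$ and $\alpha>0$. Each $J$ corresponds to an interval on $\Gamma_t$. Among the finitely many relevant lengths, take the maximal $J_0$ on which $\psi$ has mean greater than $\alpha$, and apply \eqref{tele} to them. For every point $z$ counted on the right, $M_\Gamma\psi\gtrsim\alpha$ on the support of $a_z$ in $\Gamma_t$. Integration in $\alpha$ gives
\[
\sum_k\int e_{B,k}\psi\,dy\le\LL\int_{z\in B}\int a_z\,M_\Gamma\psi\,dy\,dz .
\]
Summing over $B$ and integrating in $t$ yields $\int e\psi\le\LL\int\tilde NM_\Gamma\psi$. The lemma follows by duality. $\Box$

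\subsection{Proof of Lemma \ref{rank}}

Fix the width $k$. It suffices to treat one level $d$. We organise the dyadic pairs $(I,\omega)$ with $|I||\omega|=2^k$ into \emph{runs}, which play the role of trees.

A run $T$ that occupies $(\hat I,\omega)$ moves on to $(I,\hat\omega)$ if $\frac78d\le\mu_I(\hat\omega)\le\frac32d$. Otherwise it ends on that branch. If two runs arrive at the same pair, only one continues. A new run then starts at each unoccupied pair with $d\le\mu_I(\omega)<\frac54d$. We write $I\in T$ if $T$ occupies a pair $(I,\omega_T(I))$. At most $2/d$ runs are present at any time.

\begin{claim}\label{runs}
The number of runs that start at $I$ is a sequence with Carleson constant $O(1/d)$.
\end{claim}

Let $B$ be active at width $k$, and take a point $z$ of $B$ at this width with $I_z$ maximal. Some run $T$ occupies $(I_z,\omega_{z,k})$. Call $B$ \emph{internal} to $T$ if $\hat I_B\in T$, and \emph{crossing} otherwise. By \eqref{star}, the track of $B$ satisfies $\theta(I)\in\omega_T(I)$ for all $I\in T$ between $\hat I_B$ and $I_z$. In particular, every point $z'$ of an internal bundle has $\omega_{z',k}=\omega_T(I_{z'})$.

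\begin{claim}\label{poly}
For each run $T$, the number of bundles internal to $T$ with $I_B=I$ is a sequence with Carleson constant $O(\eta^{-5})$.
\end{claim}

Assuming the two claims, define
\[
\rho(I,t)=1+d\cdot\#\{\text{runs present at some $I'$ with }t\in I'\subset\hat I\}.
\]
For $B$ internal to $T$, define also
\[
\rho_B'=1+\frac1d\sum_{B'\text{ internal to }T,\ t\in I_{B'}\subset I_B}(\pi_{B',k}+\varepsilon).
\]
For crossing bundles put $\rho_B'=1$. Set $\varrho_{B,k}=(\rho(I_B,t)\rho_B')^2$.

\pf{Proof of (a).} Fix a point and an interval $I\ni t$. It suffices to show that
\begin{equation}\label{lin}
\sum_{B:\ t\in I_B\subset I}\frac{\pi_{B,k}+\varepsilon}{(\rho'_B)^2}\lesssim K\rho(I,t).
\end{equation}
Indeed, $\rho$ is monotone in $I$, so (a) then follows by summing over dyadic values of $\rho$.

The bundles internal to one run contribute at most $d$, because $\sum_ix_i/(1+x_1+\dots+x_i)^2\le1$ for $x_i\ge0$. Each run that occurs is counted in $\rho(I,t)$.

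A crossing bundle contributes $\lesssim Km_B$ by Lemma \ref{basic}(i). Let $I^\circ\ni t$ be the last interval of its run $T$. If $I^\circ\subset\hat I$, then $T$ is counted in $\rho(I,t)$. In this case $I_B$ is the first $k$-stop of the track below $I^\circ$, and $\theta(I^\circ)\in\omega_T(I^\circ)$. By \eqref{wts}, these bundles have total weight $O(d)$ for each run. Otherwise the track is present at $\hat I$, and $I_B$ is its first $k$-stop below $\hat I$. These bundles have total weight $O(1)$. This proves \eqref{lin}.

\pf{Proof of (b).} By Claim \ref{runs} and \eqref{JN}, the normalised $L^{8q}(I_B)$ norm of $\rho(I_B,\cdot)$ is $O(q)$. It remains to bound the same norm of $\rho_B'$ by $\LL$ on a line $\ell$ of slope $\theta_B$, when $B$ is internal to $T$.

The terms $\varepsilon$ are handled by Claim \ref{poly} and \eqref{JN}, since $\varepsilon\eta^{-5}\le d$.

For a given $t$, a bundle $B'$ that has a point $z$ with $I_z\supset\hat I_B$ is determined by its track. That track satisfies $\theta(\hat I_B)\in\omega_T(\hat I_B)$. By \eqref{wts} and Lemma \ref{basic}(i), these bundles contribute $O(K)$ to $\rho_B'$.

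A point $z$ of any other $B'$ has $I_z\subset I_B$ and $I_z\in T$, and the slopes $u_z,\theta_z,\theta_B$ all lie in $\omega_T(I_z)$. If $z$ contributes to $\pi_{B',k}$ on $\ell$, then by (P) it lies within $C2^k$ of $\ell$ on its leaf. So the sum of these $\pi_{B',k}$ on $\ell$ is at most $\sum_{I\subset I_B,\,I\in T}\alpha_I\one_I(t)$, where
\[
\alpha_I|I|=2^{-k}\big|\{z:\ I_z=I,\ u_z\in\omega_T(I),\ \operatorname{dist}(z,\ell)\le C2^k\}\big| .
\]
The sets on the right are disjoint. Given $I_0\in T$, partition it into its maximal subintervals $I'\notin T$. On each $I'$, the relevant leaves satisfy $u(t)\in\omega_T(\hat I')$, and these $t$ have measure at most $3d|I'|$. Hence $(\alpha_I)$ has Carleson constant $O(d)$, and \eqref{JN} completes the proof of (b). $\Box$

\pf{Proof of Claim \ref{runs}:} give a pair of mass $x$ the value $U(x)=\min(x,d)$ if it is unoccupied, and $V(x)=\frac15x+\frac7{10}d$ if it is occupied. Then $V\le U$ on $[\frac78d,\frac32d]$, and $V\ge U$ elsewhere. The total value at any time lies in $[0,1]$.

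Both functions are concave, so replacing $\mu_{\hat I}$ by $\mu_I$ does not increase the expected total. Joining two sibling intervals of masses $x,y$ does not increase it either. If neither is occupied, this is the subadditivity of $U$. If the first is occupied, the new value is at most
\[
V(\min(x+y,\tfrac32d))\le V(x)+\tfrac15\min(y,\tfrac32d)\le V(x)+\min(U(y),V(y)).
\]
Starting a run lowers the total by at least $d-V(\frac54d)=d/20$. So the expected number of runs started strictly below a given interval is at most $20/d$. $\Box$

\pf{Proof of Claim \ref{poly}:} at most $O(1/\eta)$ bundles share an interval. It therefore suffices to take $I_0\in T$ and a random $t\in I_0$, and to bound the expected number of internal bundles with $t\in I_B\subsetneq I_0$.

Say that a cell is \emph{visited} at $I\in T$ if it contains a slope that has mass at least $20\eta$ of $\omega_T(I)$ on each side. By the first discarding rule, the cell of each bundle in question is either present at $I_0$ or visited later. We show that the expected number of visited cells is $O(\eta^{-3})$. This is enough. Indeed, by orthogonality of martingale increments, a cell has $O(\eta^{-2})$ further epochs in expectation, and Lemma \ref{basic}(iv) applies to each epoch.

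Divide the run below $I_0$ into \emph{phases}. A phase that begins at $I$, with $\omega=\omega_T(I)$, lasts as long as $\mu_{I'}(\omega_T(I')\setminus\omega)\le\eta$. At the changes of phase, the sets $\{t\in I':u(t)\in\omega_T(I')\setminus\omega\}$ are disjoint and have measure greater than $\eta|I'|$. So the expected number of phases is $O(1/\eta)$. It remains to show that one phase has $O(\eta^{-2})$ visited cells in expectation.

During the phase $d/2\le\mu_I(\omega)\le\frac32d$, so no cell inside $\omega$ is split. Call a split \emph{productive} if one of its pieces lies inside $\omega$. Any split that creates an endpoint in the interior of $\omega$ is productive, since two pieces cannot cover $\omega$. Consider
\[
\Pi=\sum_{S\subset\omega}\min(\mu_I(S),\eta)+\sum_{S\not\subset\omega}\mu_I(S\cap\omega)\in[0,1],
\]
where $S$ runs over the cells at time $I$. By concavity, passing to a child interval does not increase $\Pi$ in expectation. Splits do not increase it. Merges do not increase it either, since a cell of mass at most $\eta$ already contributes all its mass in $\omega$. A productive split lowers $\Pi$ by at least $\eta$. Hence the expected number of productive splits is at most $1/\eta$.

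Now follow the nonempty traces $S\cap\omega$. There are $O(1/\eta)$ of them at the start, and a productive split creates $O(1/\eta)$ new ones. Otherwise a new trace appears only when two traces merge, which lowers their number. So the expected number of traces that ever appear is $O(\eta^{-2})$.

During its life, a trace belongs to at most one cell contained in $\omega$, since a second one would require a productive split. It may belong to many successive cells that are not contained in $\omega$. When such a cell is visited, its trace has mass at least $19\eta$. When it was created, it had mass at most $4\eta$. Thus each visited cell of this kind after the first requires an upcrossing of $[4\eta,19\eta]$ by the mass of the trace. A nonnegative martingale makes $O(1)$ such upcrossings in expectation. This proves the claim, and with it Lemma \ref{rank}. $\Box$

\end{document}
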